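\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathcal L}
\newcommand{\id}{\mathit{id}}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hvol}{h_{\mathrm{vol}}}

\begin{document}

\title{Pseudo-rotations with positive entropy and the Brjuno condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth Hamiltonian diffeomorphisms of $\CP^n$, $n\geq 2$, which have exactly $n+1$ periodic points and positive metric entropy. The construction starts from an element $R_\alpha$ of any Hamiltonian circle action in dimension at least four, and it works whenever $\alpha$ is a Brjuno number. We also show that this arithmetic condition is optimal: on a monotone manifold, positive topological entropy forces the spectral norms of the iterates to satisfy a Brjuno condition.
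\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that a pseudo-rotation, that is, a Hamiltonian diffeomorphism with finitely many periodic points, can have positive entropy. Such maps exist on $\CP^n$ for every $n\geq2$. They have the minimal number of periodic points, all their iterates are non-degenerate, and their entropy is positive even with respect to the symplectic volume.

More precisely, let $R_t$ be a Hamiltonian circle action on a closed symplectic manifold of dimension at least four. For every Brjuno number $\alpha$ we find a $C^\infty$-limit of conjugates of $R_\alpha$ which has the same periodic points as $R_\alpha$ and arbitrarily large metric entropy. Conversely, if $\alpha$ is an irrational number which is not Brjuno and the manifold is monotone, we prove that every such limit has zero topological entropy.

Our starting point is the work of \c Cineli \cite{Ci}. On products with Zehnder's torus, of dimension at least six, he constructed Hamiltonian diffeomorphisms with positive topological entropy whose iterates have no finite bars in their Floer barcodes. Thus the barcode entropy of \cite{CGG21} can be smaller than the topological entropy. These maps are degenerate and fix two hypersurfaces pointwise. He raised the problems of finding an example with finitely many periodic points, and a strongly non-degenerate example whose periodic orbits grow more slowly than the entropy. He also recorded the conjecture that pseudo-rotations of $\CP^n$ have zero entropy. Theorem \ref{thm1} solves both problems and disproves the conjecture.

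On surfaces, pseudo-rotations have zero entropy by Katok's theorem \cite{Ka}, so dimension four is the lowest possible. Pseudo-rotations of the disc are $C^0$-rigid when the rotation number is exponentially Liouville \cite{Br}, and more generally when it is not Brjuno \cite{A-Z}, although mixing examples have recently appeared \cite{SM}. In higher dimensions, rigidity and hence zero entropy were known in the exponentially Liouville case. This is due to Ginzburg and G\"urel \cite{GG} for $\CP^n$, and to Joksimovi\'c and Seyfaddini \cite{JS} for pseudo-rotations which are limits of conjugates of rotations. The latter authors asked whether all such limits have zero entropy, and whether their derivatives grow subexponentially. Theorem \ref{thm1} answers both questions in the negative. Theorem \ref{thm2} extends the vanishing of entropy, on monotone manifolds, to the whole non-Brjuno range.

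Several of our tools have precedents. The construction is a variant of the conjugation method \cite{AK}, with a mirror symmetry like that of Wilson's plug \cite{Wi}. For linear quasi-periodic cocycles, Wang and You \cite{WY} showed that a positive exponent can occur in a smooth limit of cocycles with zero exponent. Averaging the logarithm of a norm over rotations is familiar from \cite{AB}, and our selection of denominators resembles the one in \cite{AFK}. In the converse we treat low-energy Floer cylinders as families of pseudo-orbits, following \cite{Br,GG,CGG21}. We combine this with a determinant bound modelled on the log-H\"older continuity of the density of states \cite{CS}.

Some questions remain open. Our examples are not ergodic, and the rotations from which they start belong to circle actions. We do not know whether a pseudo-rotation with positive entropy can be ergodic, or can have rationally independent rotation angles at its fixed points.

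\section{Main results}

Write $\T=\R/\Z$. The data for the construction are:
\begin{itemize}
\item[--] a closed connected symplectic manifold $(M^{2n},\omega)$ with $n\geq 2$,
\item[--] an effective Hamiltonian circle action $R_t$, $t\in\T$, on $M$,
\item[--] an irrational number $\alpha$, with continued fraction denominators $q_k$.
\end{itemize}
Recall that $\alpha$ is a \emph{Brjuno number} if $\sum_k (\log q_{k+1})/q_k<\infty$. Almost every number is Brjuno. We denote by $\hvol$ the metric entropy with respect to the normalized symplectic volume.

\begin{Theorem}\label{thm1}
Let $\alpha$ be a Brjuno number and let $A>0$. There exists a smooth $\varphi\in\Ham(M,\omega)$ with the following properties:
\begin{enumerate}
\item $\varphi$ is a $C^\infty$-limit of maps $h_jR_\alpha h_j^{-1}$ with $h_j\in\Ham(M,\omega)$,
\item the periodic points of $\varphi$ are exactly the fixed points of the action, and $\varphi=R_\alpha$ near these points,
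\item $\htop(\varphi)\geq\hvol(\varphi)\geq A$.
\end{enumerate}
\end{Theorem}

\begin{Example}
Suppose that the action has isolated fixed points. The eigenvalues of $D\varphi$ at these points have the form $e^{2\pi i w\alpha}$ with $w\in\Z\setminus\{0\}$. Hence $\varphi$ is a pseudo-rotation and all its iterates are non-degenerate. On $\CP^n$ one can take
\[
R_t[z_0:\dots:z_n]=[z_0:e^{2\pi it}z_1:\dots:e^{2\pi int}z_n],
\]
and then $\varphi$ has exactly $n+1$ periodic points.
\end{Example}

The converse does not require a circle action. Here $\gamma$ is the spectral norm; see Section \ref{sec:floer}.

\begin{Theorem}\label{thm2}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed monotone symplectic manifold, and set $\epsilon_j=\min_{1\leq k\leq 2^j}\gamma(\varphi^k)$. If
\[
\sum_j 2^{-j}\log(1/\epsilon_j)=+\infty,
\]
then $\htop(\varphi)=0$.
\end{Theorem}

Let us outline the two proofs. Near a free orbit, $R_\alpha$ is the product of a rotation with the identity map of a disc. After a conjugation, the disc is moved alternately by a map $u$ and by $u^{-1}$. We insert very small maps $g_i$, called kicks, between these factors. For well chosen kicks, the word $u^{-1}g_{2m-1}u\cdots g_2u^{-1}g_1u$ expands almost as much as its factors do together. We then insert the inverse kicks in the reverse order. The new map is again conjugate to $R_\alpha$, and the step can be repeated with the long word in place of $u$. The Brjuno condition makes the losses of expansion summable.

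For Theorem \ref{thm2}, we show that if $\gamma(\varphi^k)$ is small, then an orbit segment of length $k$ either nearly closes up or has very poor shadowing properties. When the series diverges, the second alternative is rare along a subsequence, for every invariant measure.

Together the theorems determine the exact arithmetic threshold. The \emph{mean index vector} $\vec\Delta\in(\R/2(n+1)\Z)^{n+1}$ of a map of $\CP^n$ with $n+1$ periodic points lists the mean indices of these points \cite{GG}.

\begin{Corollary}\label{cor1}
Let $M$, $R_t$ and $\alpha$ be as above, with $M$ monotone. The following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\alpha$ is a Brjuno number,
\item some Hamiltonian diffeomorphism with positive topological entropy is a $C^\infty$-limit of conjugates of $R_\alpha$ in $\Ham(M,\omega)$.
\end{enumerate}
If $M=\CP^n$ and the action has isolated fixed points, they are also equivalent to:
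\begin{enumerate}[label=(\roman*),start=3]
\item some Hamiltonian diffeomorphism with $n+1$ periodic points and the same mean index vector as $R_\alpha$ has positive topological entropy.
\end{enumerate}
\end{Corollary}

\begin{proof}
Theorem \ref{thm1} shows that (i) implies (ii) and (iii). For (iii), note that the Hamiltonian isotopy from $R_\alpha$ to $\varphi$ constructed below is supported away from the fixed points.

Suppose that $\alpha$ is not Brjuno. A limit $\varphi$ as in (ii) satisfies $\gamma(\varphi^k)=\gamma(R_{k\alpha})\leq C\|k\alpha\|$. By \eqref{eq:nonbrjuno} and Theorem \ref{thm2}, it has zero entropy. In case (iii), $\vec\Delta$ is $\alpha$ times an integer vector. Then \eqref{eq:GG} gives $\gamma(\varphi^{2(n+1)k})\leq C\|k\alpha\|$ whenever $\|k\alpha\|$ is small, and we apply Theorem \ref{thm2} to $\varphi^{2(n+1)}$.
\end{proof}

The construction is local, so it has further applications. They are proved in Section \ref{sec:global}.

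\begin{Corollary}\label{cor2}
Let $n\geq2$.
\begin{enumerate}[label=(\roman*)]
\item Every closed monotone symplectic manifold of dimension $2n$ carries Hamiltonian diffeomorphisms with zero barcode entropy and arbitrarily large metric entropy.
\item The standard contact sphere $S^{2n+1}$ carries a Reeb flow with exactly $n+1$ simple closed orbits and positive metric entropy.
\end{enumerate}
\end{Corollary}

\section{Preliminaries}

\subsection{Conventions and notation}

All maps and Hamiltonians are $C^\infty$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$, the flow is $\varphi_H^t$, and $\Ham_c$ is the group generated by compactly supported Hamiltonians. We call $M$ \emph{monotone} if $[\omega]$ is a non-negative multiple of $c_1(TM)$ on $\pi_2(M)$. This includes symplectically aspherical manifolds. For $t\in\R$, the distance from $t$ to $\Z$ is $\|t\|$.

Let $\lambda^+$ be the top Lyapunov exponent of a volume preserving diffeomorphism $\varphi$. By Kingman's theorem, Pesin's formula \cite{Pe} and the variational principle,
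\begin{equation}\label{eq:pesin}
\htop(\varphi)\geq\hvol(\varphi)\geq\int\lambda^+=\lim_{k\to\infty}\frac1k\int\log\|D\varphi^k\|.
\end{equation}

\subsection{Continued fractions}

Let $Q^-<Q<Q^+$ be consecutive denominators of $\alpha$. We use two classical facts; see \cite{He}.
\begin{itemize}
\item[(C1)] There are arcs $I$ and $I'$ with $|I|<1/Q$ and $|I'|<1/Q^+$ such that the arcs $I+t\alpha$, $0\leq t<Q$, and $I'+t\alpha$, $0\leq t<Q^-$, have disjoint interiors and cover $\T$.
\item[(C2)] (Denjoy--Koksma.) If $E$ is a union of at most $P$ arcs, then any $Q$ consecutive points of an orbit of the rotation by $\alpha$ include between $Q|E|-2P$ and $Q|E|+2P$ points of $E$.
\end{itemize}
If $\alpha$ is not Brjuno, then
\begin{equation}\label{eq:nonbrjuno}
\sum_j2^{-j}\log\Big(1\big/\min_{1\leq k\leq2^j}\|k\alpha\|\Big)=\infty.
\end{equation}
Indeed, the indices $k$ with $q_{k+1}<2q_k$ contribute a finite amount to the Brjuno series. For each other $k$ take $j$ with $q_k\leq 2^j<2q_k$. These $j$ are distinct, and the $j$-th term of \eqref{eq:nonbrjuno} is at least $(\log q_{k+1})/2q_k$.

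\subsection{Floer homology and the spectral norm}\label{sec:floer}

Let $M$ be closed and monotone. We use Floer homology over $\mathbb F_2$, generated by capped orbits and filtered by the action $\mathcal A$; see \cite{MS,Sa}. Let $c(a,K)$ be the spectral invariant of a quantum homology class $a$. The spectral norm is
\[
\gamma(\psi)=\inf_K\big(c([M],K)+c([M],\bar K)\big),
\]
where $K$ generates $\psi$ and $\bar K$ generates the inverse isotopy. It is non-degenerate, conjugation invariant and bounded by the Hofer norm. In particular, by \cite{On}, it is $C^\infty$-continuous on $\Ham(M,\omega)$. The triangle inequality for spectral invariants gives
\begin{equation}\label{eq:gamma}
\gamma(\psi)\geq\inf_K\big(c([M],K)-c([pt],K)\big).
\end{equation}
We need two standard facts about Floer trajectories.
\begin{itemize}
\item[(F1)] Fix a one-periodic Hamiltonian $H$ and a compatible almost complex structure $J$. There are $\epsilon_*,C>0$ with the following property. For every $k$ and all $k$-periodic data sufficiently $C^\infty$-close to $(H,J)$, a Floer trajectory $u\colon\R\times\R/k\Z\to M$ of energy $E<\epsilon_*$ satisfies $|\partial_su|\leq CE^{1/4}$.
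\item[(F2)] For non-degenerate regular data and a generic point $p\in M$, counting the Floer trajectories $v$ of relative index $2n$ with $v(0,0)=p$ defines a chain map $\Phi$. It induces quantum multiplication by $[pt]$.
\end{itemize}
The estimate in (F1) is local in the domain, so the constants do not depend on $k$; see \cite[Sec.~1.5]{Sa} and \cite{Br,GG}.

Finally, Ginzburg and G\"urel \cite[Sec.~5]{GG} show that a Hamiltonian diffeomorphism of $\CP^n$ with $n+1$ periodic points satisfies
\begin{equation}\label{eq:GG}
\gamma(\varphi^k)\leq C\|k\vec\Delta\|
\end{equation}
whenever the distance $\|k\vec\Delta\|$ from $k\vec\Delta$ to zero is small. We use this only for Corollary \ref{cor1}(iii).

\section{Proof of Theorem \ref{thm1}}

We work in the model
\[
X=\T\times Z\times N,\qquad Z=(-1,1)^{2n-3},\qquad N=\{x\in\C:|x|<1\}.
\]
The symplectic form is the standard one, with the first coordinate of $Z$ conjugate to $\theta\in\T$. Norms and volumes are Euclidean. Let $R(\theta,\zeta,x)=(\theta+\alpha,\zeta,x)$.

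\begin{Proposition}\label{prop:local}
Let $\alpha$ be a Brjuno number and let $A>0$. There are $h_j\in\Ham_c(X)$, supported in a fixed compact set, such that $h_jRh_j^{-1}$ converges in $C^\infty$ to a map $\varphi\in\Ham_c(X)\circ R$. This map has no periodic points, and $\int_X\lambda^+\geq A$.
\end{Proposition}

\subsection{Kicks}

For $u\in\Ham_c(N)$ put
\[
L(u)=\int_N\log\|Du\|\geq0.
\]
A matrix in $SL_2(\R)$ has the same norm as its inverse, so $L(u^{-1})=L(u)$.

Let $N_j=\{|x|<3/4-2^{-j-2}\}$ for $j\geq0$. For $j\geq1$ fix a function $\beta_j$ which is supported in $N_j$, equals $1$ on the $2^{-j-3}$-neighborhood of $N_{j-1}$, and satisfies $\|\beta_j\|_{C^r}\leq C_r2^{jr}$.

Let $s\in\R$ and $c\in\C$ with $|s|,|c|\leq\delta$, where $\delta$ is small. The rigid motion $x\mapsto e^{is}x+c$ is the time-one map of a quadratic polynomial $F_{s,c}$ with coefficients $O(\delta)$. We call the time-one map $g$ of $\beta_jF_{s,c}$ a \emph{$(j,\delta)$-kick}. There is a universal $\delta_*\in(0,1)$ such that, for $\delta\leq\delta_*4^{-j}$,
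\[
\|Dg^{\pm1}\|\leq2\ \text{ on }N,\qquad g^{-1}(y)=e^{-is}(y-c)\ \text{ for }y\in N_{j-1}.
\]

\begin{Lemma}\label{lem:kick}
There is a universal constant $C_*$ with the following property. Let $v,w\in\Ham_c(N)$ with $v$ supported in $N_{j-1}$, and let $0<\delta\leq\delta_*4^{-j}$. Then some $(j,\delta)$-kick $g$ satisfies
\[
L(vgw)\geq L(v)+L(w)-C_*\log(1/\delta).
\]
\end{Lemma}

\begin{proof}
Put $V(y)=Dv(y)$ and $W(y')=Dw(w^{-1}y')$. All our maps preserve area, so $L(v)+L(w)-L(vgw)=\int_Ne(y)\,dy$, where
\[
e(y)=\log\|V(y)\|+\log\|W(y')\|-\log\|V(y)\,Dg(y')\,W(y')\|,\qquad y'=g^{-1}y.
\]
If $y\notin N_{j-1}$, then $V(y)$ is the identity and $e(y)\leq\log2$.

Let $y\in N_{j-1}$, so that $Dg(y')$ is the rotation by $s$. Let $a(y)$ be the angle of a vector most expanded by $V(y)$. Let $b(y')$ be the angle of the image of a vector most expanded by $W(y')$. Both angles can be chosen measurably, and they do not depend on $g$. Then
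\[
e(y)\leq-\log|\cos(s+b(y')-a(y))|.
\]
We average over $|s|\leq\delta$ and $|c|\leq\delta$. For fixed $y$ and $s$, the change of variables $c\mapsto y'=e^{-is}(y-c)$ preserves area, and $|y'-y|\leq2\delta$. Hence the average of $e(y)$ is at most
\[
\frac1{2\pi\delta^3}\int_{|y'-y|\leq2\delta}\int_{-\delta}^{\delta}-\log|\cos(s+b(y')-a(y))|\,ds\,dy'\leq C\log(1/\delta).
\]
Here we used that the inner integral is $O(\delta\log(1/\delta))$, uniformly in the angles. Now integrate in $y$, and choose $(s,c)$ for which $\int e$ does not exceed its average.
\end{proof}

\subsection{Towers}

The next lemma tells us where to place the kicks. This is the only point at which the Brjuno condition enters.

\begin{Lemma}\label{lem:towers}
There are positive integers $Q_j,m_j$ for $j\geq1$, and disjoint sets $E_j,E_j^*\subset\T$ for $j\geq0$, each a finite union of open arcs, with the following properties.
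\begin{itemize}
\item[(T1)] Every orbit of the rotation by $\alpha$ visits $E_j$ and $E_j^*$ alternately, and consecutive visits are at least $2^j$ steps apart. The sets $E_0$ and $E_0^*$ have disjoint closures.
\item[(T2)] For each $j\geq1$ there is a finite family of \emph{towers}. A tower consists of an open arc $J$ and integers $0=t_0<t_1<\dots<t_{4m_j-1}$. The arc $J+t_i\alpha$ lies in $E_{j-1}$ for even $i$ and in $E_{j-1}^*$ for odd $i$. The floors $J+t\alpha$, $0\leq t\leq t_{4m_j-1}$, of all towers in the family are pairwise disjoint. Moreover,
\[
E_j=\bigcup J^\circ,\qquad E_j^*=\bigcup\,(J^\circ+t_{2m_j}\alpha),
\]
where $J^\circ$ is obtained from $J$ by removing an arc of length $Q_j^{-2}$ at each end.
\item[(T3)] We have $Q_j\geq4^j/\delta_*$ and $Q_{j+1}\geq Q_j^2$. The measures $\nu_j=|E_j|$ satisfy
\[
(1-2^{-j})\nu_{j-1}\leq2m_j\nu_j\leq\nu_{j-1},\qquad\sum_j\nu_{j-1}\log Q_j<\infty.
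\]
\end{itemize}
\end{Lemma}

\begin{proof}
We first select the $Q_j$ among the denominators of $\alpha$. Start with a large denominator $D_1$, and let $D_{i+1}$ be the largest denominator not exceeding $(D_i^+)^4$. Then $D_{i+2}\geq D_{i+1}^+>D_i^4$. Delete every $D_i$ for which $D_{i+1}<D_i^2$. No two consecutive terms are deleted, so the remaining terms $Q_j$ satisfy
\begin{equation}\label{eq:Q}
Q_j^2\leq Q_{j+1}\leq(Q_j^+)^8.
\end{equation}
Since $Q_1$ can be taken as large as we like, we may assume that $Q_j\geq4^j/\delta_*$.

Let $E_0$ be a short arc and let $E_0^*=E_0+\alpha$. We proceed by induction, with two additional hypotheses: each of $E_j$ and $E_j^*$ consists of at most $P_j=24^{j^2}$ arcs, and $\nu_j\geq Q_{j+1}^{-1/2}/2$. They hold for $j=0$ if $Q_1$ is large.

For the step from $j-1$ to $j$, write $E=E_{j-1}$, $E^*=E_{j-1}^*$, $\nu=\nu_{j-1}$, $P=P_{j-1}$ and $Q=Q_j$. Set
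\[
G=\lceil4^jQ/Q^+\rceil\leq4^j,\qquad m=m_j=\Big\lfloor\frac{Q\nu-2P-1}{2G}\Big\rfloor.
\]
We have $Q\nu\geq Q_j^{1/2}/2$ and $Q_j\geq Q_1^{2^{j-1}}$. Thus, if $Q_1$ is large enough, then at every step
\begin{equation}\label{eq:large}
20(P+G)\leq4^{-j}Q\nu.
\end{equation}
In particular, $Q\nu/2\leq2mG\leq Q\nu$ and $m\geq1$.

Consider the partition (C1). Each of the at most $4P$ endpoints of $E$ and $E^*$ is interior to at most one of its arcs. Cut $I$ or $I'$ at the corresponding point. We obtain at most $4P+2$ columns with open floors. They are \emph{tall}, of height $Q$, or \emph{short}, of height $Q^-$. Each floor lies in $E$, lies in $E^*$, or misses both. In the first two cases we call it \emph{marked}. Marked floors alternate between $E$ and $E^*$ along a column.

In each column, starting from the bottom, form disjoint groups of $4m$ consecutive marked floors, each beginning with a floor in $E$. Form as many groups as possible, but not more than $G$. Each group, together with the unmarked floors between its members, is a tower. Discard the towers with $|J|\leq2Q^{-2}$, and define $E_j$ and $E_j^*$ by (T2). There are at most $(4P+2)G\leq P_j$ towers.

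An orbit meets $E_j\cup E_j^*$ only while it runs through a tower, first in $E_j$ and then in $E_j^*$. Both sets lie in $E$, so the orbit visits $E^*$ between any two such visits. This proves (T1). The inequality $2m\nu_j\leq\nu$ is clear.

We now bound the part of $E$ which is lost. By (C2), a tall column has at least $2mG+1$ floors in $E$, so it contains $G$ groups. Any column with $G$ groups leaves at most
\[
Q\nu+2P-2mG\leq4P+2G+1
\]
floors in $E$ unused. A column with fewer groups is short, and it leaves at most $2m$ such floors unused. The total width of all columns is at most $2/Q$, and that of the short ones is at most $1/Q^+$. So the unused part of $E$ has measure at most
\[
\frac{8P+4G+2}{Q}+\frac{2m}{Q^+}\leq\frac{8P+4G+2}{Q}+4^{-j}\nu.
\]
Trimming and discarding towers loses at most $2m\cdot2Q^{-2}(4P+2)G\leq(8P+4)/Q$ more. By \eqref{eq:large},
\[
2m\nu_j\geq(1-2\cdot4^{-j})\nu\geq(1-2^{-j})\nu.
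\]
It follows that
\[
\frac1{2Q_j}\leq\frac{\nu}{4m}\leq\nu_j\leq\frac{\nu}{2m}\leq\frac{2G}{Q}\leq\frac2{Q_j}+\frac{2\cdot4^j}{Q_j^+}.
\]
The lower bound and \eqref{eq:Q} close the induction. The upper bound and \eqref{eq:Q} give
\[
\sum_{j\geq1}\nu_j\log Q_{j+1}\leq16\sum_{j\geq1}\Big(\frac{\log Q_j^+}{Q_j}+4^j\,\frac{\log Q_j^+}{Q_j^+}\Big).
\]
The first series on the right converges because $\alpha$ is Brjuno. The second converges because $Q_j$ grows doubly exponentially.
\end{proof}

\subsection{The conjugacies}

Choose integers $r_j\geq1$ tending to infinity so slowly that
\[
\Sigma=\sum_jr_j\nu_{j-1}\log Q_j<\infty,
\]
and put $\delta_j=Q_j^{-r_j}\leq\delta_*4^{-j}$. Let
\[
Z_j=\big(-\tfrac12-2^{-j-2},\tfrac12+2^{-j-2}\big)^{2n-3},\quad S_j=E_j\times Z_j\times N,\quad S_j^*=E_j^*\times Z_j\times N.
\]
We construct $h_j\in\Ham_c(X)$ and $u_j\in\Ham_c(N)$, with $u_j$ supported in $N_j$, such that
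\begin{equation}\label{eq:hyp}
h_j=\id\ \text{ on }S_j,\qquad h_j=\id\times u_j\ \text{ on }S_j^*.
\end{equation}
We write $\varphi_j=h_jRh_j^{-1}$.

Let $u_0$ be the time-one map of a non-zero radial Hamiltonian $F_0$ supported in $N_0$. Multiplying $F_0$ by a large constant makes the twist of $u_0$, and hence $L(u_0)$, as large as we like. We arrange that
\begin{equation}\label{eq:u0}
\tfrac14\nu_0L(u_0)-C_*\Sigma\geq A.
\end{equation}
This is possible because $\Sigma$ does not depend on $u_0$. Let $h_0$ be the time-one map of $\chi_0F_0$, where $\chi_0\in C_c^\infty(\T\times Z)$ equals $0$ on $E_0\times Z_0$ and $1$ on $E_0^*\times Z_0$.

Suppose that $h=h_{j-1}$ and $u=u_{j-1}$ are given, and let $m=m_j$. Put $w_1=u$. For $1\leq i\leq2m-1$ put $w_{i+1}=u^{(-1)^i}g_iw_i$, where $g_i$ is a $(j,\delta_j)$-kick provided by Lemma \ref{lem:kick}. Then
\[
u_j:=w_{2m}=(u^{-1}g_{2m-1}u)\,g_{2m-2}\cdots(u^{-1}g_3u)\,g_2\,(u^{-1}g_1u)
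\]
is supported in $N_j$, and
\begin{equation}\label{eq:growth}
L(u_j)\geq2m_j\big(L(u_{j-1})-C_*r_j\log Q_j\big).
\end{equation}
Let $F_i$ be the Hamiltonian of the kick $g_i$.

Consider a tower $(J,t_i)$ of level $j$, and let $Y=J\times Z_{j-1}\times N$. Choose $\chi\in C_c^\infty(J\times Z_{j-1})$ equal to $1$ on $J^\circ\times Z_j$, with $\|\chi\|_{C^r}\leq C_rQ_j^{2r}$. Let $\hat g_i\in\Ham_c(Y)$ be the time-one map of $\chi F_i$. On $J^\circ\times Z_j\times N$ it equals $\id\times g_i$. For $1\leq i\leq2m-1$ define
\[
a_i=\begin{cases}\hat g_i,&i\text{ even},\\ (\id\times u)^{-1}\,\hat g_i\,(\id\times u),&i\text{ odd}.\end{cases}
\]
Extend this sequence by mirror symmetry: $a_{2m}=\id$ and $a_{4m-i}=a_i^{-1}$. Note that $i$ and $4m-i$ have the same parity.

For $0\leq t\leq t_{4m-1}$ put $b_t=a_i\cdots a_2a_1\in\Ham_c(Y)$, where $i$ is the largest index with $t_i\leq t$. Then $b_0=\id$. By the mirror symmetry, $b_{t_{4m-1}}=\id$ on all of $Y$. In the middle of the tower,
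\[
b_{t_{2m}}=\id\times u_j\quad\text{on }J^\circ\times Z_j\times N.
\]

Define $f\in\Ham_c(X)$ to be $R^tb_tR^{-t}$ on $R^tY$, for all floors of all towers of level $j$, and the identity elsewhere. Set $h_j=hf$. Since $S_j\cup S_j^*\subset S_{j-1}$, where $h=\id$, property \eqref{eq:hyp} holds for $h_j$.

Next we compute
\[
\kappa_j:=\varphi_j\varphi_{j-1}^{-1}=h\,(fRf^{-1}R^{-1})\,h^{-1}.
\]
The map $f$ is the identity over the bottom and top floors of every tower. Therefore $fRf^{-1}R^{-1}$ equals $R^tb_tb_{t-1}^{-1}R^{-t}$ on $R^tY$ for $1\leq t\leq t_{4m-1}$, and it is the identity elsewhere. In other words, it is supported in the sets $R^{t_i}Y$, $i\geq1$, where it equals $R^{t_i}a_iR^{-t_i}$.

On $R^{t_i}Y$ the map $h$ is the identity for even $i$ and $\id\times u$ for odd $i$. Conjugation by $h$ thus cancels the factors $\id\times u$ in $a_i$. We conclude that on $R^{t_i}Y$ the map $\kappa_j$ is the translate by $R^{t_i}$ of
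\[
\hat g_i\ \text{ if }i<2m,\qquad\id\ \text{ if }i=2m,\qquad\hat g_{4m-i}^{-1}\ \text{ if }i>2m.
\]
So $\kappa_j$ is the time-one map of a Hamiltonian $K_j$ which is a sum of translates of the functions $\pm\chi F_i$ with disjoint supports. Hence
\begin{equation}\label{eq:K}
\operatorname{supp}K_j\subset S_{j-1}\cup S_{j-1}^*,\qquad\|K_j\|_{C^r}\leq C_rQ_j^{2r-r_j}.
\end{equation}
The essential point is that this bound does not involve the derivatives of $u_{j-1}$.

For each $r$, the norms in \eqref{eq:K} decay faster than any exponential in $j$. Run $K_j$, reparametrized by a bump function, during the time interval $[1-2^{1-j},1-2^{-j}]$. The result is a smooth compactly supported Hamiltonian on $[0,1]\times X$. Thus $\varphi_j=\kappa_j\cdots\kappa_1\varphi_0$ converges in $C^\infty$ to a map $\varphi\in\Ham_c(X)\circ R$. By construction, the supports of all $h_j$ lie in one compact set.

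\subsection{Periodic points and exponents}

We show first that $\varphi$ has no periodic points. The sets $W_j=S_j\cup S_j^*$ decrease with $j$. By \eqref{eq:K}, the map $\varphi\varphi_j^{-1}$ is the identity outside $W_j$, and therefore it preserves $W_j$. So the $\varphi$-orbit of any point agrees with its $\varphi_j$-orbit until the first positive time at which they enter $W_j$, and this time is the same for both.

By \eqref{eq:hyp} we have $h_j(W_j)=W_j$. Hence (T1) shows that points of $W_j$ need at least $2^j$ steps to return to $W_j$, under $\varphi_j$ and thus under $\varphi$. A periodic orbit of $\varphi$ of period less than $2^j$ must then avoid $W_j$, so it is a periodic orbit of $\varphi_j$. This is impossible, because $\varphi_j$ is conjugate to $R$.

We turn to the Lyapunov exponent. By \eqref{eq:growth} and (T3),
\[
\nu_jL(u_j)\geq(1-2^{-j})\,\nu_{j-1}L(u_{j-1})-C_*r_j\nu_{j-1}\log Q_j.
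\]
Since $\prod_{j\geq1}(1-2^{-j})>1/4$, it follows from \eqref{eq:u0} that
\begin{equation}\label{eq:A}
\nu_jL(u_j)\geq A\quad\text{for all }j.
\end{equation}

For $z=(\theta,\zeta,x)\in S_j$, let $\tau=\tau(z)$ be the time $t_{2m_j}$ of the tower containing $\theta$. By \eqref{eq:hyp}, $\varphi_j^\tau=R^\tau\circ(\id\times u_j)$ near $z$. In particular,
\[
\|D\varphi_j^\tau(z)\|\geq\|Du_j(x)\|.
\]
Fix $k\geq1$ and put $\ell_j=\log\|D\varphi_j^k\|\geq0$. Let $\Lambda$ bound $\log\|D\varphi_j\|$ for all $j$. Cut $[0,\tau]$ into intervals of length $k$ and two shorter end pieces, and average over the $k$ ways of doing so. This gives
\[
\log\|Du_j(x)\|\leq2k\Lambda+\frac1k\sum_{0\leq t<\tau}\ell_j(\varphi_j^tz).
\]
The points $\varphi_j^tz=h_j(R^tz)$, for $z\in S_j$ and $0\leq t<\tau(z)$, are all distinct. Integrating over $S_j$, we obtain
\[
\frac1k\int_X\log\|D\varphi_j^k\|\geq|Z_j|\,\nu_j\big(L(u_j)-2\pi k\Lambda\big).
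\]
Let $j\to\infty$ with $k$ fixed. We have $|Z_j|\geq1$ and $\nu_j\to0$, so \eqref{eq:A} yields
\[
\frac1k\int_X\log\|D\varphi^k\|\geq A.
\]
Letting $k\to\infty$ proves Proposition \ref{prop:local}. \qed

\subsection{From the model to closed manifolds}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm1}]
An effective circle action has a free orbit. By the equivariant Darboux theorem, a neighborhood of this orbit is a product $\T\times(-a,a)\times B^{2n-2}$ on which the circle rotates the first factor. After rescaling, we obtain an equivariant embedding $X\to M$ which is symplectic up to a constant factor.

Apply Proposition \ref{prop:local}, and extend $h_j$ by the identity and $\varphi$ by $R_\alpha$. Since $\alpha$ is irrational, the periodic points of $R_\alpha$ are the fixed points of the action, and these lie outside the support of $\varphi R_\alpha^{-1}$. This gives (1) and (2). The constant in Proposition \ref{prop:local} is arbitrary, so (3) follows from \eqref{eq:pesin}.
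\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix a Brjuno number $\alpha\in(0,1)$.

(i) In a Darboux ball, take a compactly supported radial Hamiltonian $F$ whose time-one map $\varphi_F$ equals $z\mapsto e^{2\pi i\alpha}z$ on a spherical shell. The map $\varphi_F$ rotates each sphere rigidly, so $\htop(\varphi_F)=0$. Proposition \ref{prop:local}, applied inside the shell, gives a limit $\varphi$ of conjugates of $\varphi_F$ with large metric entropy. Barcodes are conjugation invariant and continuous, so $\varphi$ and $\varphi_F$ have the same barcode entropy. By \cite[Thm.~A]{CGG21}, it is at most $\htop(\varphi_F)=0$.

(ii) Consider the ellipsoid
\[
\pi|z_0|^2+\sum_{l=1}^n(l+\alpha)\pi|z_l|^2=1
\]
with the radial Liouville form $\lambda_{st}$. The numbers $1,1+\alpha,\dots,n+\alpha$ have pairwise irrational ratios, so there are exactly $n+1$ simple closed Reeb orbits. Identify the page $B=\{z_0>0\}$ with a domain in $\C^n$. The return time to $B$ is $1$ and the return map is $R_\alpha=e^{2\pi i\alpha}\id$. On the flow box $(0,1)\times B$ the contact form is $dt+\lambda_{st}$.

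Proposition \ref{prop:local} gives a map $R_\alpha\varphi_K^1$ with a positive exponent on a set of positive volume and no periodic points other than $0$. Here $K$ has compact support in $(0,1)\times(\C^n\setminus\{0\})$. Replacing $K$ by $\epsilon^2K(t,z/\epsilon)$ conjugates this map by a dilation. So we may assume that $K$ is $C^1$-small and supported in the flow box.

Now replace the contact form on the flow box by $(1-K)\,dt+\lambda_{st}$. The new form is contact and, by Gray's theorem, defines the standard structure. Its Reeb field is a positive multiple of $\partial_t+X_K$, so the return map is $R_\alpha\varphi_K^1$. The closed orbits are unchanged, and the metric entropy is positive by the formulas of Pesin and Abramov.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Fix a one-periodic Hamiltonian $H$ generating $\varphi$ and a compatible almost complex structure $J$. We use the associated metric, with distance $d$, and we write $\dim M=2n$. Constants in this section depend only on $H$ and $J$.

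\subsection{The shadowing constant}

For $x\in M$ put $x_t=\varphi^t(x)$. Consider the surjective operator
\[
\LL_{x,k}\colon\bigoplus_{t=0}^kT_{x_t}M\to\bigoplus_{t=1}^kT_{x_t}M,\qquad(\LL_{x,k}\,\xi)_t=\xi_t-D\varphi\,\xi_{t-1},
\]
with $\ell^2$-norms on both sides. Define
\[
\sigma_k(x)=\min\Big\{1,\ \min_{\|\eta\|=1}\|\LL_{x,k}^*\eta\|\Big\}.
\]
Extending $\eta$ by zero shows that $\sigma_k(x)$ is non-increasing in $k$. Moreover,
\begin{equation}\label{eq:dist}
\operatorname{dist}(\xi,\ker\LL_{x,k})\leq\|\LL_{x,k}\,\xi\|/\sigma_k(x).
\end{equation}

\begin{Lemma}\label{lem:det}
Let $\mu$ be a $\varphi$-invariant probability measure, and let $1\geq s_{j_0}\geq s_{j_0+1}\geq\dots$ be positive numbers. Put $p_j=\mu\{x:\sigma_{2^j}(x)<s_j\}$. Then
\[
\sum_{j>j_0}2^{-j}p_j\log(s_{j-1}/s_j)<\infty.
\]
\end{Lemma}

\begin{proof}
Let $T$ be large. The operator $\LL_{x,T}^*$ has $2nT$ singular values, each at most $1+\sup\|D\varphi\|$. The restriction of $\LL_{x,T}$ to the summands with $t\geq1$ is unipotent. Hence $\det(\LL_{x,T}\LL_{x,T}^*)\geq1$, that is, the product of the singular values is at least $1$. Let $\mathcal N(x,s)$ be the number of singular values less than $s$. It follows that
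\begin{equation}\label{eq:thouless}
\int_0^1\mathcal N(x,s)\,\frac{ds}s\leq2nT\log\big(1+\sup\|D\varphi\|\big).
\end{equation}

Let $k=2^j$. The interval $[0,T]$ contains $\lfloor T/(k+1)\rfloor$ disjoint windows $[t,t+k]$ with $t$ divisible by $k+1$. If $\sigma_k(x_t)<s_j$, there is a unit vector $\eta$ such that $\eta$ and $\LL_{x,T}^*\eta$ are both supported in the window and $\|\LL_{x,T}^*\eta\|<s_j$. By the min-max principle, $\mathcal N(x,s_j)$ is at least the number of such windows. Since $\mu$ is invariant,
\[
\int\mathcal N(x,s)\,d\mu(x)\geq\lfloor T/(2^j+1)\rfloor\,p_j\quad\text{for }s_j\leq s\leq s_{j-1}.
\]
Insert this in the $\mu$-integral of \eqref{eq:thouless}, divide by $T$ and let $T\to\infty$.
\end{proof}

\subsection{A lower bound for the spectral norm}

The following inequality plays the role of the H\"older inequality of \cite{JS}. It involves the shadowing constant in place of the norm of $D\varphi^k$.

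\begin{Proposition}\label{prop:gamma}
There is $c_0>0$ such that for all $x\in M$ and $k\geq1$,
\[
\gamma(\varphi^k)\geq c_0\,k^{-2}\min\{\sigma_k(x),\,d(x,\varphi^kx)\}^8.
\]
\end{Proposition}

\begin{proof}
Let $\sigma$ denote the minimum, and assume that $\sigma>0$. For small constants $c_1,c_2>0$ put
\[
\rho=c_1\sigma,\qquad\delta=c_1\rho\sigma/\sqrt k,\qquad\epsilon=c_2\delta^4.
\]
We will prove that $\gamma(\varphi^k)\geq\epsilon$. The idea is to deform the condition that a Floer trajectory passes through $x$ into the condition that it follows the whole segment $x_0,\dots,x_k$. The latter is impossible at low energy.

\smallskip\noindent\emph{Step 1: a family of constraints.}
Let $\mathcal P\subset M^{k+1}$ be the compact set of sequences $z=(z_0,\dots,z_k)$ with $z_k=z_0$ and $d(\varphi(z_{t-1}),z_t)\leq\delta$ for $1\leq t\leq k$. Choose smooth maps $\xi_t\colon M\to T_{x_t}M$ which equal $\exp_{x_t}^{-1}$ on balls of a fixed radius. Write $\xi(z)=(\xi_t(z_t))_{t=0}^k$.

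Fix a smooth function $b\colon\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\tau\in[0,k]$, let $B_\tau$ be the operator on $\bigoplus_{t=0}^kT_{x_t}M$ which multiplies the $t$-th summand by $b(\tau-t+1)$. It acts as the identity on the $0$-th summand.

Let $\mathcal K=\ker\LL_{x,k}$. The $0$-th component identifies $\mathcal K$, and hence each $B_\tau\mathcal K$, with $T_xM$. Define $\Psi(\tau,z)\in T_xM$ to be the orthogonal projection of $B_\tau\xi(z)$ to $B_\tau\mathcal K$, under this identification. Then $\Psi$ is smooth and $\Psi(0,z)=\xi_0(z_0)$. Finally, let
\[
r(\tau,z)^2=\sum_{t=0}^kb(\tau-t+1)^2\,d(z_t,x_t)^2.
\]
We claim that for $z\in\mathcal P$:
\begin{itemize}
\item[(a)] $r(k,z)>\rho$;
\item[(b)] if $r(\tau,z)=\rho$, then $\Psi(\tau,z)\neq0$.
\end{itemize}
If (a) failed, then $z_0=z_k$ would give $d(x_0,x_k)\leq2\rho<\sigma$, contrary to the definition of $\sigma$.

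To prove (b), let $\tau\in[l-1,l]$ with $l$ an integer in $[1,k]$. Then $\sum_{t<l}d(z_t,x_t)^2\leq\rho^2$ and $d(z_l,x_l)\leq C\rho+\delta$. So the first $l+1$ components of $\xi=\xi(z)$ are given by the inverse exponential maps, and $\|B_\tau\xi\|=\rho$. By Taylor's formula,
\[
|\xi_t-D\varphi\,\xi_{t-1}|\leq C(\delta+|\xi_{t-1}|^2),\qquad1\leq t\leq l.
\]
Since $\sigma_l(x)\geq\sigma$, inequality \eqref{eq:dist} bounds the distance from $(\xi_0,\dots,\xi_l)$ to $\ker\LL_{x,l}$ by
\[
C(\sqrt k\,\delta+\rho^2)/\sigma=2Cc_1\rho\leq\rho/2.
\]
This kernel is the truncation of $\mathcal K$, and $B_\tau$ has norm one and vanishes on the summands with $t>l$. Hence $B_\tau\xi$ lies within $\rho/2$ of $B_\tau\mathcal K$. As it has norm $\rho$, its projection is non-zero. This proves (b).

By compactness, $|\Psi|$ is bounded below by a positive number on the set in (b). We will use a generic $a\in T_xM$ with $|a|$ smaller than this number and smaller than $\rho$.

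\smallskip\noindent\emph{Step 2: low-energy trajectories.}
Let $K$ be any $k$-periodic Hamiltonian with $\varphi_K^k=\varphi^k$. Then $\ell_t=\varphi_H^t(\varphi_K^t)^{-1}$ is a $k$-periodic loop. Let $(K',J')$ be a non-degenerate regular pair which is very close to $(K,\ell_t^*J)$.

If $v$ is a Floer trajectory for $(K',J')$, then $u(s,t)=\ell_t(v(s,t))$ is a Floer trajectory of the same energy for data close to $(H,J)$. Put
\[
z(v)=(u(0,0),u(0,1),\dots,u(0,k)),
\]
and note that $u(0,0)=v(0,0)$. By the Floer equation, (F1) also bounds the difference between $\partial_tu$ and the Hamiltonian vector field. Gronwall's inequality then shows that $z(v)\in\mathcal P$ whenever $v$ has energy less than $\epsilon$, provided that $c_2$ and the perturbation are small. We also take $c_2$ so small that $\epsilon$ is less than every positive value of $\omega$ on $\pi_2(M)$.

\smallskip\noindent\emph{Step 3: a chain homotopy.}
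Let $\bar y$ and $\bar y'$ be capped orbits of $K'$ with $\mathcal A(\bar y)-\mathcal A(\bar y')<\epsilon$, and let $i$ be the difference of their indices. Consider the space $\mathcal M(\bar y,\bar y')$ of pairs $(\tau,v)$ such that $\tau\in[0,k]$, $v$ is a parametrized Floer trajectory from $\bar y$ to $\bar y'$, and
\[
r(\tau,z(v))<\rho,\qquad\Psi(\tau,z(v))=a.
\]
By Sard's theorem, for generic $a$ all these spaces are manifolds with boundary, of dimension $i+1-2n$. By (a), there are no points with $\tau=k$. The boundary at $\tau=0$ consists of the trajectories with $v(0,0)=\exp_x(a)$, which define the map $\Phi$ in (F2).

By (b) and the choice of $a$, no sequence in $\mathcal M(\bar y,\bar y')$ approaches the set $r=\rho$. The energy is too small for bubbling. Thus the only source of non-compactness is the breaking of trajectories. The constraint depends only on the circle $s=0$, so exactly one component of a broken limit carries it.

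Define an operator $D$ on the Floer complex by counting the points of the zero-dimensional spaces $\mathcal M(\bar y,\bar y')$. Its coefficient is set to zero when the action difference is at least $\epsilon$. Now count the boundary points and the ends of the one-dimensional spaces, using the usual Floer gluing. All pieces of a broken trajectory again have energy less than $\epsilon$, so we obtain
\[
\big\langle(\Phi+\partial D+D\partial)\bar y,\bar y'\big\rangle=0\quad\text{whenever }\mathcal A(\bar y)-\mathcal A(\bar y')<\epsilon.
\]
In other words, $\Phi$ is chain homotopic to a map which lowers the action by at least $\epsilon$.

Applying this map to cycles which represent $[M]$, we find that
\[
c([pt],K')\leq c([M],K')-\epsilon.
\]
Let $K'\to K$. Since $K$ was arbitrary, \eqref{eq:gamma} gives $\gamma(\varphi^k)\geq\epsilon=c_2c_1^8\sigma^8/k^2$.
\end{proof}

\subsection{Vanishing of the entropy}

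If some $\epsilon_j$ is zero, then $\varphi$ has finite order and we are done. Otherwise, the divergence of the series implies that $\epsilon_j$ decreases to zero. Put $s_j=\epsilon_j^{1/10}$, which is at most $1$ for $j\geq j_0$. Choose $k_j\in[1,2^j]$ with $\gamma(\varphi^{k_j})=\epsilon_j$.

Summation by parts turns the hypothesis into
\[
\sum_{j>j_0}2^{-j}\log(s_{j-1}/s_j)=\infty.
\]
The indices with $s_j>4^{-j}$ contribute a finite amount. So the series still diverges over the set $\mathcal J=\{j>j_0:s_j\leq4^{-j}\}$. Let $\mu$ be any invariant probability measure. By Lemma \ref{lem:det}, $p_j\to0$ along a subsequence of $\mathcal J$.

For large $j\in\mathcal J$ we have
\[
\gamma(\varphi^{k_j})=s_j^{10}\leq16^{-j}s_j^8<c_0\,k_j^{-2}s_j^8.
\]
By Proposition \ref{prop:gamma}, every $x$ with $\sigma_{2^j}(x)\geq s_j$ therefore satisfies $d(x,\varphi^{k_j}x)<s_j$. These points form a set of measure $1-p_j$. Hence, along the subsequence, $\varphi^{k_j}$ converges to the identity in $\mu$-measure.

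It follows that $\mu(U\triangle\varphi^{-k_j}U)\to0$ for every Borel set $U$. For a finite partition $\mathcal U$ we then have
\[
h_\mu(\varphi,\mathcal U)=H_\mu\Big(\mathcal U\,\Big|\bigvee_{i\geq1}\varphi^{-i}\mathcal U\Big)\leq H_\mu(\mathcal U\mid\varphi^{-k_j}\mathcal U)\to0.
\]
Thus every invariant measure has zero entropy, and $\htop(\varphi)=0$ by the variational principle. \qed

\end{document}
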